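# On the positivity of $L(\frac12,\Pi\otimes\mu)$ for $\mathrm U_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\mathrm{GL}_n$ over an imaginary quadratic field. Under two hypotheses, which are automatic if $n$ is odd and prime to $7$, we prove that $L(\frac12,\Pi\otimes\mu)>0$ for all but finitely many of the conjugate symplectic character twists $\Pi\otimes\mu$ of bounded conductor and root number $1$.

## 1. Introduction

Let $K\subset\mathbb C$ be an imaginary quadratic field, $c$ its complex conjugation, and $\eta$ the corresponding quadratic character of the idèles $\mathbb A^\times$ of $\mathbb Q$. Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_K)$ with $\Pi^c\simeq\widetilde\Pi$. We take $\Pi$ to be regular algebraic, so that the parameter of $\Pi_\infty$ is $\bigoplus_i(z/\bar z)^{a_i}$ with $a_1>\dots>a_n$ in $\frac{n-1}2+\mathbb Z$.

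Denote by $\mathcal X$ the set of unitary Hecke characters $\mu$ of $K$ whose restriction to $\mathbb A^\times$ is $\eta^n$. Then $\mu_\infty=(z/\bar z)^{k(\mu)}$ with $k(\mu)\in\frac n2+\mathbb Z$. Call $\mu$ *dominant* if the numbers $a_i+k(\mu)$ all have the same sign. In that case the automorphic induction of $\Pi\otimes\mu$ is a symplectic cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A)$, and the theorem of Lapid and Rallis ([LR03]) gives $L(\frac12,\Pi\otimes\mu)\ge0$. Equality holds if the root number is $-1$, and one expects that it rarely holds for any other reason. We confirm this in arbitrary rank, under the following hypotheses.

- **(D)** $\Pi$ is the base change, at every place, of an automorphic representation $\pi$ of a definite unitary group $\mathrm U(V)$.
- **(I)** For infinitely many primes $p$ split in $K$, one of the mod $p$ Galois representations attached to $\Pi$ is absolutely irreducible.

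**Theorem 1.** *Assume* (D) *and* (I)*, and let $\mathfrak f$ be a nonzero ideal of $\mathcal O_K$. Then*
$$L(\tfrac12,\Pi\otimes\mu)>0$$
*for all but finitely many $\mu\in\mathcal X$ of conductor dividing $\mathfrak f$ with $\varepsilon(\frac12,\Pi\otimes\mu)=1$.*

Both hypotheses hold if $n$ is odd and prime to $7$. They hold for every $n$ if $\Pi$ is square-integrable at a finite place that is not split over $\mathbb Q$. Indeed, unless $n\equiv2\pmod4$ there is a definite unitary group that is quasi-split at all primes, and in the remaining case one exception at a chosen nonsplit prime suffices. Hypothesis (D) then follows from [Mok15], [KMSW]. Hypothesis (I) is always expected. It is proved in [FW, Cor. 1.2] if neither $4$ nor $7$ divides $n$, and it follows from [TY07] and [BLGGT14, Prop. 5.3.2] if $\Pi$ is square-integrable at some finite place.

For $n=1$ the theorem is essentially due to Greenberg ([Gre83], [Gre85]), and its counterpart for twists of finite order to Rohrlich ([Roh84]). For $n=2$, generic nonvanishing in anticyclotomic families is obtained from Waldspurger's formula and the distribution of CM points ([CV07], [Bra], [Hsi14]). In higher rank even the existence of one nonvanishing twist is a conjecture of Jiang and Zhang, who proved it for $n\le4$ ([JZ20]). Theorem 1 implies that conjecture for our $\Pi$ (see §2.2).

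The family is too thin for the method of moments: it has $O(X)$ members with $|k(\mu)|\le X$, and their analytic conductors reach $X^{2n}$. Even for the much larger family of all Dirichlet twists, that method currently stops at $n=4$ ([RY]). The $p$-adic method of [DJR20], [Eis20] works in any rank. However, it starts from a noncentral critical value, and a self-dual family contains none.

Here is a special case.

**Theorem 2.** *Let $f$ be a holomorphic newform of even weight and trivial character, without complex multiplication, and let $m\ge0$ with $m\not\equiv1\pmod 4$. Let $\psi$ be a unitary Hecke character of $K$ with $\psi|_{\mathbb A^\times}=\eta$, and let $\theta_j$ be the automorphic induction of $\psi^j$. Then $L(\frac12,\mathrm{sym}^mf\times\theta_j)>0$ for all but finitely many $j\equiv m+1\pmod2$ for which the root number is $1$.*

The proof of Theorem 1 first leaves the family and then returns to it. Fix an everywhere unramified anticyclotomic character $\lambda$ of infinite order. By $\ell$-adic interpolation it is enough to find a single nonzero value among the twists by $\mu\lambda^j$.

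We begin by twisting by characters $\chi_1,\dots,\chi_t$ of finite order and of prime conductors $\ell_1,\dots,\ell_t$, chosen to make a $p$-adic Selmer group small. A theorem of Skinner and Urban ([SU06]) then gives a nonzero central value, whose conductor we do not control. However, each $\chi_i$ can be taken to be an $\ell_i$-adic limit of powers of $\lambda$. The square root of the central value is a theta integral, and we show that it is $\ell$-adically continuous at *every* split prime $\ell$, with no ordinarity condition on $\Pi$. Working at $\ell_1,\dots,\ell_t$ in turn, we therefore replace each $\chi_i$ by a power of $\lambda$ and keep the value nonzero.

The same argument allows the conductor to grow at one split prime.

**Theorem 3.** *Assume* (D) *and* (I)*. Let $\mathfrak f$ be a nonzero ideal and $\ell$ a prime split in $K$. Then $L(\frac12,\Pi\otimes\mu)>0$ for all but finitely many dominant $\mu\in\mathcal X$ of conductor dividing $\mathfrak f\ell^\infty$ with $\varepsilon(\frac12,\Pi\otimes\mu)=1$.*

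Several of the ideas have precedents. Lowering Selmer ranks by tame twists is the method of Mazur and Rubin ([MR10], [MR18]), of which we need a version requiring only irreducibility. The interpolation follows the treatment of theta functions with complex multiplication in [Fin06], [BK10]; see also [HLS05]. The passage between weights and characters of finite order, and the comparison of the two ends of an anticyclotomic family, go back to [Gre83]. Tame twists and Selmer bounds are also combined with theta lifts, for another purpose, in the preprint [Liu], which we do not use.

The deep input is [SU06], stated in §2. Through it, and through the verification of (D), our results rely on the endoscopic classification for unitary groups and share its dependence on the twisted weighted fundamental lemma. The method does not treat nondominant twists of growing conductor, or representations that are not algebraic.

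## 2. The setup

In this section we deduce the theorems from four lemmas, whose proofs occupy §3. Write $L(\mu)=L(\frac12,\Pi\otimes\mu)$ and $\varepsilon(\mu)=\varepsilon(\frac12,\Pi\otimes\mu)$, and put
$$\mathcal X^+=\{\mu\in\mathcal X: a_n+k(\mu)>0\}.$$
Replacing $(\Pi,\mu)$ by $(\Pi^c,\mu^c)$ preserves the $L$-function and the hypotheses, so among dominant characters it suffices to treat $\mathcal X^+$. The representations $\Pi$ and $\pi$ are tempered ([Car12]). In particular, omitting finitely many Euler factors does not affect the vanishing of $L(\mu)$.

Let $\mathrm U_1$ be the norm one torus of $K$. A *twist* will mean a character $\xi$ of $\mathrm U_1(\mathbb Q)\backslash \mathrm U_1(\mathbb A)$. We write $\xi_\infty(u)=u^{k(\xi)}$, and regard $\xi$ as a Hecke character through $x\mapsto x/\bar x$. The twists act simply transitively on $\mathcal X$, and $k(\mu\xi)=k(\mu)+k(\xi)$. If $\xi_v$ is trivial at every nonsplit prime $v$, then
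$$\varepsilon(\mu\xi)=\varepsilon(\mu)\prod_{i=1}^n\operatorname{sgn}(a_i+k(\mu))\operatorname{sgn}(a_i+k(\mu\xi)).\tag{1}$$
To see this, compute the local root numbers with an additive character of $\mathbb A_K$ trivial on $K+\mathbb A$. The two factors above a split prime have product $1$, and the factors at nonsplit primes are unchanged. For $a\in\frac12+\mathbb Z$ the root number of $(z/\bar z)^a$ is a fixed sign times $\operatorname{sgn}a$.

For each split prime $\ell$ fix an isomorphism $\iota_\ell:\mathbb C\to\mathbb C_\ell$. For the primes in (I), choose it so that the residual representation is irreducible. It singles out a place $\mathfrak l\mid\ell$, and $\mathrm U_1(\mathbb Q_\ell)=K_{\mathfrak l}^\times=\mathbb Q_\ell^\times$. The $\ell$-adic avatar
$$\hat\xi(u)=\iota_\ell(\xi(u))\,u_\ell^{k(\xi)}$$
is a continuous character of the profinite group $\mathcal C=\mathrm U_1(\mathbb Q)\backslash\mathrm U_1(\mathbb A_f)$, and it determines $\xi$. By a *measure* we mean a finite $\mathbb C_\ell$-linear combination of measures with values in the integers of a complete discretely valued subfield $F\subset\mathbb C_\ell$.

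**Lemma 1.** *Let $\ell$ be a split prime and $U$ a compact open subgroup of $\mathrm U_1(\mathbb A_f^\ell)$. Let $\mu\in\mathcal X^+$ with $L(\mu)\ne0$. There is a measure $\nu$ on $\mathcal C/U$, of nonzero total mass, such that for every twist $\xi$ trivial on $U$ with $\mu\xi\in\mathcal X^+$,*
$$\int\hat\xi\,d\nu\ne0\quad\Longrightarrow\quad L(\mu\xi)\ne0 .$$

Fix a twist $\lambda$ with $k(\lambda)>0$ that is trivial on the maximal compact subgroup of $\mathrm U_1(\mathbb A_f)$. By finiteness of the class number, after replacing $\lambda$ by a power we may assume that $\lambda(\mathrm U_1(\mathbb A_f))\subset K^\times$. Every positive power of $\lambda$ has the same properties.

For an odd split prime $\ell$, the avatar $\hat\lambda$ takes values in $\mathbb Z_\ell^\times$. Define a twist $\tau_\ell$ of order dividing $\ell-1$ by the uniform limit
$$\hat\tau_\ell=\lim_{m\to\infty}\hat\lambda^{\ell^m}.\tag{2}$$
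It is unramified outside $\ell$ and trivial at the nonsplit primes. On $\mathbb Z_\ell^\times$ it is the $k(\lambda)$-th power of the Teichmüller character.

Let $p\nmid2k(\lambda)$ be a prime as in (I). For $\mu\in\mathcal X$ let $M(\mu)$ be the $p$-adic representation of $G_K$ whose $L$-function is $L(s+\frac12,\Pi\otimes\mu)$. It is absolutely irreducible. Writing $N^*=N^\vee(1)$, we have the following ([BLGGT14, Th. 2.1.1], [Car12]).

- $M(\mu)^c\simeq M(\mu)^*$, and $M(\mu\xi)=M(\mu)\otimes\hat\xi$, where $\hat\xi$ is the $p$-adic avatar viewed as a Galois character.
- $M(\mu)$ is pure of weight $-1$ at every finite place not above $p$.
- $M(\mu)$ is de Rham. The two places above $p$ can be labelled $\mathfrak q_\pm$ so that its Hodge–Tate weights at $\mathfrak q_\pm$ are $\pm(a_i+k(\mu))-\frac12$. Here the cyclotomic character has weight $-1$.

Let $h(\mu)$ be the dimension of the Bloch–Kato Selmer group $H^1_f(K,M(\mu))$. We use the following case of the main results of [SU06]; see also [Wan, Th. 1.2] and the sentence following it.

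**Theorem (Skinner–Urban).** *Assume* (D)*. Suppose that $p$ is an odd split prime at which $\Pi$ and $\mu$ are unramified, and that $M(\mu)$ is residually absolutely irreducible. Suppose that $\mu$ is dominant and that $|a_i+k(\mu)|\ge\frac32$ for all $i$.*

(a) *If $L(\mu)=0$ then $h(\mu)\ge1$.*

(b) *If $L(\mu)=0$ and $\varepsilon(\mu)=1$ then $h(\mu)\ge2$.*

The paper [SU06] assumes the existence and the expected local properties of the Galois representations attached to holomorphic cusp forms on unitary groups. These are now supplied by base change ([Mok15], [KMSW]) and the references above. We will need (b) only for even $n$.

**Lemma 2.** *For each $\mu\in\mathcal X$ there are integers $r_+(\mu)$ and $r_-(\mu)$ such that $h(\mu\lambda^{\pm(p-1)j})=r_\pm(\mu)$ for all large $j$.*

**Lemma 3.** *Let $\mu\in\mathcal X$, and let $\mathcal Q\subset\{+,-\}$ be such that $r_\bullet(\mu)\ge1$ for all $\bullet\in\mathcal Q$. There are an odd split prime $\ell\ne p$ and a power $\chi$ of $\tau_\ell$ such that*
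$$r_\bullet(\mu\chi)\le\max(r_\bullet(\mu)-1,\,1)\qquad\text{for all }\bullet\in\mathcal Q.$$

**Lemma 4.** *If $n$ is odd then $r_+(\mu)\not\equiv r_-(\mu)\pmod2$.*

**2.1. *Proof of Theorems 1 and 3.*** The main step is the following.

**Proposition 1.** *If $\mu\in\mathcal X^+$ and $\varepsilon(\mu)=1$, then $L(\mu\lambda^j)\ne0$ for some $j\ge0$.*

*Proof.* Choose $p$ as above, with $\Pi$ and $\mu$ unramified at $p$. We first find a product $\chi=\prod_i\tau_{\ell_i}^{b_i}$, with $b_i\ge0$ and $\ell_i\ne p$, such that
$$L(\mu\chi\lambda^{(p-1)j})\ne0\quad\text{for all large }j.\tag{3}$$
For any such product, (1) gives $\varepsilon(\mu\chi\lambda^{(p-1)j})=1$ and $\varepsilon(\mu\chi\lambda^{-(p-1)j})=(-1)^n$ for large $j$.

If $n$ is even, apply Lemma 3 repeatedly with $\mathcal Q=\{+\}$ until $r_+(\mu\chi)\le1$. Then (3) follows from (b).

If $n$ is odd, apply Lemma 3 with $\mathcal Q=\{+,-\}$ as long as both $r_+$ and $r_-$ are positive. By Lemma 4 one of them is then at least $2$, so their sum decreases at each step. We arrive at $\chi$ with $r_+(\mu\chi)\,r_-(\mu\chi)=0$. Since $\varepsilon(\mu\chi\lambda^{-(p-1)j})=-1$ for large $j$, part (a) shows that $r_-(\mu\chi)\geq1$. Hence $r_+(\mu\chi)=0$, and (3) follows from (a).

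It remains to remove the factors of $\chi$. Suppose that $\mu'\in\mathcal X^+$, $b\ge0$ and $L(\mu'\tau_\ell^b)\ne0$. Apply Lemma 1 to $\mu'\tau_\ell^b$ at the prime $\ell$, with $U$ maximal, and put $\xi_m=\tau_\ell^{-b}\lambda^{b\ell^m}$. By (2), the $\ell$-adic avatars $\hat\xi_m$ tend uniformly to $1$. Therefore $\int\hat\xi_m\,d\nu\ne0$ for large $m$, and so $L(\mu'\lambda^{b\ell^m})\ne0$. Starting from (3) and doing this for each factor of $\chi$ proves the proposition. ∎

We now prove Theorem 3. There is a compact open $U\subset\mathrm U_1(\mathbb A_f^\ell)$ on which the ratio of any two characters in $\mathcal X$ of conductor dividing $\mathfrak f\ell^\infty$ is trivial. We have $\mathcal C/U\simeq\mathbb Z_\ell\times B$ with $B$ finite. Call two such characters equivalent if the avatar of their ratio is trivial on $B$. There are finitely many classes. Replacing $\lambda$ by a power, assume that $\hat\lambda$ is trivial on $B$.

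Consider a class containing some $\mu\in\mathcal X^+$ with $\varepsilon(\mu)=1$. By Proposition 1 it contains some $\mu_1\in\mathcal X^+$ with $L(\mu_1)\ne0$. Let $\nu$ be the measure that Lemma 1 attaches to $\mu_1$. For $\hat\xi$ trivial on $B$, the integral $\int\hat\xi\,d\nu$ is the value at $\hat\xi(\gamma)-1$ of a nonzero bounded power series, where $\gamma$ is a generator of $\mathbb Z_\ell$.

The coefficients of this series lie in a finite-dimensional $F$-subspace of $\mathbb C_\ell$. Their nonzero absolute values thus lie in finitely many cosets of $|F^\times|$, and so they attain their supremum. By Weierstrass preparation the series has finitely many zeros. Hence $L$ vanishes at only finitely many members of the class that lie in $\mathcal X^+$.

It remains to determine the sign. For $\mu\in\mathcal X^+$ the representations $\Pi\otimes\mu$ and $(\Pi\otimes\mu)^c$ differ at infinity, so the automorphic induction of $\Pi\otimes\mu$ is cuspidal ([AC89]). Its partial exterior square $L$-function is
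$$L^S(s,\Pi\otimes\mu,\wedge^2)\,L^S(s,\Pi,\mathrm{As}^{(-1)^{n-1}}).$$
At $s=1$ the first factor does not vanish ([Sha81]), and the second has a pole because $\Pi$ comes from $\mathrm U(V)$. The induced representation is therefore symplectic, and $L(\mu)\ge0$ by [LR03, Th. 1]. This proves Theorem 3.

Theorem 1 follows, since only finitely many $\mu\in\mathcal X$ of conductor dividing $\mathfrak f$ fail to be dominant. ∎

**2.2. *Proof of Theorem 2.*** By [NT21], $\mathrm{sym}^mf$ is cuspidal automorphic. For large $p$ the image of $G_K$ in the mod $p$ representation of $f$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_p)$ ([Rib85]), so its $m$-th symmetric power is absolutely irreducible. The base change $\Pi$ of $\mathrm{sym}^mf$ is therefore cuspidal and satisfies (I). It satisfies (D) because $n=m+1\not\equiv2\pmod4$. The characters $\psi^j$ with $j\equiv n\pmod 2$ are distinct elements of $\mathcal X$ of bounded conductor, and Theorem 1 applies. ∎

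*Remark.* For suitable $\mathfrak f$ there are infinitely many $\mu$ as in Theorem 1. If $n$ is odd, this follows from (1). If $n$ is even, take $\mu$ dominant, highly ramified at the nonsplit primes where $K$, $\Pi$ or the additive character ramifies, and unramified at the other nonsplit primes. At a prime of the first kind the local root number is $\varepsilon(\frac12,\mu_v)^{n-1}\varepsilon(\frac12,\omega_{\Pi_v}\mu_v)$ by [JS85], and this is $1$ by [FQ73]. Hence $\varepsilon(\mu\lambda^j)=1$ for all large $j$.

## 3. $p$-adic analysis

In §§3.1–3.2 we fix a split prime $\ell$ and identify $\mathbb C$ with $\mathbb C_\ell$ by $\iota_\ell$.

**3.1. *Theta functions.*** Let $\mathbb W$ be a positive definite Hermitian space over $K$, and $\mathbb W_\infty=\mathbb W\otimes_K\mathbb C$. Let $H$ be a positive multiple of the Hermitian form whose imaginary part is rational on $\mathbb W$. For $y\in\mathbb W$ and an entire function $f$ on $\mathbb W_\infty$ put
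$$(t_yf)(z)=e^{-\pi H(z,y)-\pi H(y,y)/2}f(z+y).$$
Let $\mathcal T$ be the space of those $f$ that are fixed by $t_y$ for all $y$ in some lattice. By continuity $t_y$ acts on $\mathcal T$ for all $y\in\mathbb W\otimes\mathbb A_f$.

For a suitable additive character, the Weil representation $\omega=\omega_\infty\otimes\omega_f$ has the following classical model ([Mum91]). The space of $\omega_f$ is $\mathcal T$, the Fock space of $\omega_\infty$ is $\mathrm{Sym}(\mathbb W_\infty)$, and the theta functional is
$$\theta(P\otimes f)=(P(\partial)f)(0).$$
Since $\mathbb W_\infty=\mathbb W_{\mathfrak l}\otimes\mathbb C_\ell$, we may regard $P$ as a polynomial function on the dual $\mathbb W_{\mathfrak l}^\vee$.

**Lemma 5.** *There are $\Omega\in\mathbb C_\ell^\times$ and a nontrivial character $\zeta$ of $\mathbb Q_\ell$ with the following property. For every $f\in\mathcal T$ there is a compactly supported measure $\nu_f$ on $\mathbb W_{\mathfrak l}^\vee$ such that, as formal power series in $z$,*
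$$(t_yf)(z)=\int\zeta(\langle x,y\rangle)\,e^{\Omega\langle x,z\rangle}\,d\nu_f(x)\qquad(y\in\mathbb W_{\mathfrak l}).$$

*Proof.* The space $\mathbb W$ is an orthogonal sum of lines, and $\mathcal T$ is the tensor product of the corresponding spaces. It is therefore enough to treat $\mathbb W=K$, with $\Omega$ and $\zeta$ independent of $H$.

The curve $\mathcal E=\mathbb C/\mathcal O_K$ has a model with good ordinary reduction, and with all its endomorphisms, over a complete discretely valued field $F\subset\mathbb C_\ell$ with algebraically closed residue field. Choose an isomorphism $q:\widehat{\mathcal E}\to\widehat{\mathbb G}_m$ over $\mathcal O_F$. Formally $q=e^{\Omega z}$, which defines $\Omega$. The torsion of $\widehat{\mathcal E}$ is $\mathcal E[\mathfrak l^\infty]=\mathbb Q_\ell/\mathbb Z_\ell$, and the restriction of $q$ to it defines $\zeta$.

The elements of $\mathbb C_\ell\otimes\mathcal O_F[[q-1]]$ are exactly the series $\int e^{\Omega xz}d\nu(x)$ with $\nu$ a measure on $\mathbb Z_\ell$. The substitution $s_y:q\mapsto\zeta(y)q$ multiplies $\nu$ by $\zeta(xy)$. On the expansion of an elliptic function, $s_y$ is translation by the torsion point $y$.

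The assertion is unchanged if $z$ is rescaled by an integer, so we may assume that $f$ is fixed by $t_y$ for $y\in\mathcal O_K$. Let $\vartheta$ be the square of the reduced theta function of $\mathcal E$ with divisor $(0)$. Then $f=R\vartheta^d$ for some $d$, where $R$ is an elliptic function whose only pole is at $0$, of order at most $2d$. Thus $(q-1)^{2d}R\in\mathbb C_\ell\otimes\mathcal O_F[[q-1]]$. The operators $t_y$ and $s_y$ are both multiplicative. Normalize $\vartheta$ so that $\vartheta=(q-1)^2u(z)$ with $u(0)=1$. It then suffices to prove
$$u\in\mathcal O_F[[q-1]]^\times,\qquad t_y\vartheta=s_y\vartheta\quad(y\in K_{\mathfrak l}).$$

Let $\beta$ generate a positive power of $\mathfrak l$. Then
$$g(z)=\vartheta(\beta z)/\vartheta(\bar\beta z)$$
is an elliptic function with divisor $2\ker\beta-2\ker\bar\beta$. The group $\ker\beta$ lies in $\widehat{\mathcal E}$ and is cut out by $q^\beta-1$, while $\ker\bar\beta$ is étale. Hence $g$ is a constant times $\big((q^\beta-1)/(q^{\bar\beta}-1)\big)^2$ times a unit of $\mathcal O_F[[q-1]]$. Comparing constant terms, $u(\beta z)/u(\bar\beta z)$ is a unit. Put $\gamma=\beta/\bar\beta\in\ell\mathbb Z_\ell$. Then $u(\gamma^jz)/u(z)$ is a unit for every $j\ge1$. Since $u(\gamma^jz)\to1$ coefficientwise, $u$ is a unit.

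Next let $y\in\beta^{-1}\mathcal O_{\mathfrak l}$. Both $t_{\beta y}$ and $s_{\beta y}$ fix $\vartheta$. Computing the translate of $g$ by $y$ in two ways gives
$$\frac{\vartheta(\beta z)}{(t_{\bar\beta y}\vartheta)(\bar\beta z)}=\frac{\vartheta(\beta z)}{(s_{\bar\beta y}\vartheta)(\bar\beta z)}.$$
Since $\bar\beta$ is a unit at $\mathfrak l$ and the power of $\mathfrak l$ was arbitrary, $t_y\vartheta=s_y\vartheta$ for all $y\in K_{\mathfrak l}$. ∎

Realize $\omega_\ell$ on the Schwartz space of $\mathbb W_{\mathfrak l}^\vee$, with $y\in\mathbb W_{\mathfrak l}$ acting as multiplication by $\zeta(\langle x,y\rangle)$. The group $\mathrm U(\mathbb W)(\mathbb Q_\ell)=\mathrm{GL}(\mathbb W_{\mathfrak l})$ then acts by linear substitutions, up to a character.

Let $\Lambda\subset\mathbb W_{\mathfrak l}^\vee$ be a lattice, let $\phi^\ell$ be a vector at the other finite places, and put $f=1_\Lambda\otimes\phi^\ell$. The annihilator of $\Lambda$ fixes $f$, so $\nu_f$ is supported on $\Lambda$. Every locally constant function $\phi_\ell$ on $\Lambda$ is a combination of characters. Hence, for homogeneous $P$,
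$$\theta(P\otimes\phi_\ell\otimes\phi^\ell)=\Omega^{\deg P}\int_\Lambda P\,\phi_\ell\,d\nu_f.\tag{4}$$

**3.2. *Proof of Lemma 1.*** Let $G=\mathrm U(V)$ with $V$ positive definite. For a positive definite Hermitian space $W$ of dimension $n$ put $\mathbb W=V\otimes W$. Restrict $\omega$ to $G\times\mathrm U(W)$, using $\mu^{-1}$ as the splitting character for $G$. For a twist $\xi$ and $\varphi$ in $\pi_\xi=\pi\otimes(\xi\circ\det)$, the theta lift is
$$\theta(\phi,\varphi)(h)=\int_{G(\mathbb Q)\backslash G(\mathbb A)}\theta(\omega(g,h)\phi)\,\overline{\varphi(g)}\,dg.$$
Since $\pi_\xi$ is tempered, the local integrals
$$Z_v(\phi_v,\varphi_v)=\int_{G(\mathbb Q_v)}(\omega_v(g)\phi_v,\phi_v)\,\overline{(\pi_{\xi,v}(g)\varphi_v,\varphi_v)}\,dg$$
converge absolutely. We use two standard facts ([Li92], [HKS96], [Tan99], [Ich04], [Yam14]).

1. (Rallis inner product formula.) For factorizable data and a large finite set of places $S$,
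$$\|\theta(\phi,\varphi)\|^2=C\,L^S(\tfrac12,\Pi\otimes\mu\xi)\prod_{v\in S}Z_v(\phi_v,\varphi_v),\qquad C>0.$$
2. Take $\xi=1$. If $L(\mu)\ne0$, and $Z_\infty\not\equiv0$ for the positive definite space at infinity, then $W$ can be chosen so that $Z_v\not\equiv0$ for all $v$.

For the second fact, recall that a suitable local space exists at each prime. If the resulting collection were incoherent, the Siegel Eisenstein series attached to it would vanish at the center, and the doubling identity would give $L(\mu)=0$.

Bases of $V$ and $W$ define a determinant $\Delta\in\mathrm{Sym}^n\mathbb W$, with $g\Delta=\det(g)\Delta$. The group $G(\mathbb R)$ acts on the Fock space as $\mathrm{Sym}(V\otimes W)\otimes\det^{n/2-k(\mu)}$. The last entry of the highest weight of $\pi_\infty$ is $a_n+\frac{n-1}2$. Put
$$j_0=a_n+k(\mu)-\tfrac12\ge0.$$
By the Cauchy decomposition, $\pi_\infty$ occurs in the Fock space. Its isotypic component $\mathcal P$ consists of homogeneous polynomials of a single degree, all divisible by $\Delta^{j_0}$. In particular $Z_\infty\not\equiv0$, and we choose $W$ as in the second fact.

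Choose factorizable $\varphi\in\pi$ and $\phi$ with $\phi_\infty\in\mathcal P$ and all $Z_v\ne0$. We may take $\phi_\ell$ to be supported where $\Delta\ne0$. Indeed, $G(\mathbb Q_\ell)$ acts simply transitively on that set. If $\phi_\ell$ is the characteristic function of an orbit of a small compact open subgroup, its matrix coefficient is a positive multiple of the characteristic function of that subgroup, and so $Z_\ell>0$. By the first fact $\theta(\phi,\varphi)\ne0$. Translating $\phi$ by an element of $\mathrm U(W)(\mathbb A)$ preserves our conditions at $\infty$ and $\ell$, so we may assume that $\theta(\phi,\varphi)(1)\ne0$.

Let $\xi$ be as in the lemma and $j=k(\xi)$. Then $j\ge-j_0$, so we can define
$$\phi^\xi=\Delta^j\phi_\infty\otimes\xi_\ell(\Delta)\phi_\ell\otimes\phi^\ell,\qquad I(\xi)=\theta\big(\phi^\xi,\varphi\cdot(\xi\circ\det)\big)(1).$$
We have $I(1)\ne0$. By the first fact, $I(\xi)\ne0$ implies $L(\mu\xi)\ne0$. Moreover
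$$\omega(g)(\phi^\xi)=\xi_\infty(\det g_\infty)\,\xi_\ell(\det g_\ell)\,(\omega(g)\phi)^\xi .$$
Let $\mathbf K=G(\mathbb R)\mathbf K_\ell\mathbf K^\ell$ be a compact open subgroup of $G(\mathbb A)$ with $\det\mathbf K^\ell\subset U$. Let $g_i$ represent the finitely many classes in $G(\mathbb Q)\backslash G(\mathbb A)/\mathbf K$, and let $u_i$ be the component of $\det g_i$ away from $\infty$ and $\ell$. Then
$$I(\xi)=\sum_i\xi(u_i)^{-1}\theta(\phi_i^\xi),\qquad \phi_i=C_i\int_{\mathbf K}\overline{\varphi(g_ik)}\,\omega(g_ik)\phi\,dk,$$
where the constants $C_i$ and the vectors $\phi_i$ do not depend on $\xi$.

Each $\phi_i$ is a finite sum of tensors $P\otimes\phi'_\ell\otimes\phi'^{\,\ell}$, with $P\in\mathcal P$ and $\phi'_\ell$ supported where $\Delta\ne0$. By (4), such a tensor contributes
$$\Omega^{\deg P+nj}\int\hat\xi\big(\Delta(x)u_i^{-1}\big)\,P(x)\,\phi'_\ell(x)\,d\nu_f(x)$$
to $I(\xi)$, with $f$ independent of $\xi$. Push these measures forward to $\mathcal C/U$ by $x\mapsto\Delta(x)u_i^{-1}$ and add them. We obtain a measure $\nu$ with
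$$I(\xi)=\Omega^{nk(\xi)}\int\hat\xi\,d\nu,$$
and the lemma follows. ∎

**3.3. *Proof of Lemma 2.*** From now on the coefficients are $p$-adic. We write $E$ for a sufficiently large finite extension of $\mathbb Q_p$ and $\mathcal O$ for its integers. Let $M=M(\mu)$. Let $S$ be a finite $c$-stable set of finite places of $K$, containing those above $p$ and those at which $K/\mathbb Q$ or $M$ ramifies. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$.

For $\mathfrak q\mid p$ let $C_{\mathfrak q}(S,X)$ be the mapping fiber of
$$R\Gamma(G_S,X)\to R\Gamma(K_{\mathfrak q},X).$$
Suppose that $X$ is finite free over a complete noetherian local ring $R$ with finite residue field of characteristic $p$. Then this complex is perfect of amplitude $[0,3]$ and commutes with change of rings ([Nek06]). Its $H^0$ vanishes for all coefficients. It is therefore represented by free modules in degrees $1,2,3$. If $d:R^a\to R^b$ is the first differential, then
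$$H^1(C_{\mathfrak q}(S,X\otimes_RR'))=\ker(d\otimes R')\tag{5}$$
for each quotient or specialization $R'$ of $R$.

View $\kappa=\hat\lambda^{p-1}$ as a character of $G_K$, with image $\Gamma\simeq\mathbb Z_p$. For a continuous character $\alpha:\Gamma\to\overline{\mathbb Q}_p^\times$ put $M_\alpha=M\otimes(\alpha\circ\kappa)$. We still have $M_\alpha^c\simeq M_\alpha^*$. Define
$$r_{\mathfrak q}(M)=\min_\alpha\dim H^1(C_{\mathfrak q}(S,M_\alpha)).\tag{6}$$
By (5) with $R=\mathcal O[[\Gamma]]$, the minimum is attained for all but finitely many $\alpha$.

Call $\alpha$ *good* if it attains the minimum for both $\mathfrak q$, and $H^0(K_v,M_\alpha)=0$ for all $v\in S$. All but finitely many $\alpha$ are good. Indeed, at a nonsplit place $\kappa$ is trivial, and the vanishing follows from purity. At a split place $\kappa$ has infinite image. For $v\mid p$ this holds already on inertia. For the other split $v$, a power of the value of $\lambda$ at a uniformizer is a nonunit of $K$.

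For good $\alpha$, local duality and the Euler characteristic formula show that $H^1(K_v,M_\alpha)$ is zero for $v\in S$ prime to $p$, and has dimension $n$ for $v\mid p$. Also
$$H^1(C_{\mathfrak q}(S,M_\alpha))=\mathrm{Sel}_{\mathfrak q}(M_\alpha):=\ker\big(H^1(G_S,M_\alpha)\to H^1(K_{\mathfrak q},M_\alpha)\big).$$
It follows that $r_{\mathfrak q}(M)$ does not change when $S$ is enlarged.

For large $j$, the Hodge–Tate weights of $M\otimes\kappa^{\pm j}$ are all nonnegative at $\mathfrak q_\pm$ and all negative at $\mathfrak q_\mp$. By the dimension formula of [BK90], the local condition $H^1_f$ is zero at the first place and everything at the second. So the lemma holds with $r_\pm(\mu)=r_{\mathfrak q_\pm}(M)$. ∎

**3.4. *Proof of Lemma 4.*** Let $N=M_\alpha$ with $\alpha$ good, and write $\mathrm{cyc}$ for the cyclotomic character. There is a nondegenerate bilinear form $b$ on $N$ with $b(gx,g^cy)=\mathrm{cyc}(g)b(x,y)$, where $g^c=cgc$. By Schur's lemma it is symmetric or alternating, and since $n$ is odd it is symmetric. Hence
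$$\langle x+cy,\,x'+cy'\rangle=b(x,y')-b(x',y)$$
is a $G_{\mathbb Q}$-equivariant alternating pairing on $\mathrm{Ind}_K^{\mathbb Q}N$ with values in $E(1)$. The Tate pairing on
$$H^1(\mathbb Q_p,\mathrm{Ind}\,N)=A_+\oplus A_-,\qquad A_\pm=H^1(K_{\mathfrak q_\pm},N),$$
is therefore symmetric, and $A_\pm$ are maximal isotropic subspaces of dimension $n$.

The other local groups at places of $S$ vanish. By Poitou–Tate duality, the image $A$ of $H^1(G_S,N)$ is thus also maximal isotropic. Now
$$r_+(\mu)-r_-(\mu)=\dim(A\cap A_-)-\dim(A\cap A_+).$$
Since $n$ is odd, $A_+$ and $A_-$ belong to different families of maximal isotropic subspaces. The right-hand side is therefore odd. ∎

**3.5. *An element with a simple eigenvalue.*** The next lemma takes the place of the usual hypothesis of large image.

**Lemma 6.** *For infinitely many $\alpha$ there is $\sigma_0\in G_K$ with $\mathrm{cyc}(\sigma_0)=1$ that has $1$ as a simple eigenvalue on $M_\alpha$.*

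*Proof.* Let $\mathfrak g$ be the Lie algebra of the image of $G_K$ in $M\oplus\kappa\oplus\mathrm{cyc}$, and $\bar{\mathfrak g}$ its span over $\mathbb C_p$. The latter acts semisimply, so it is reductive. Let $\mathfrak t$ be a Cartan subalgebra and $w_1,\dots,w_n$ its weights on $M$. By [Sen73], $\bar{\mathfrak g}$ contains the Hodge–Tate operator. So some element of $\mathfrak t$ has distinct integer eigenvalues on $M$ and satisfies $d\,\mathrm{cyc}=-1$.

Suppose that $w_i=w_j$ on the kernel of $d\,\mathrm{cyc}$ for some $i\ne j$. Then $w_i-w_j=b\cdot d\,\mathrm{cyc}$, and evaluation at the element just mentioned shows that $b$ is a nonzero integer. Every $X\in\mathfrak g$ then has two eigenvalues on $M$ that differ by $b\cdot d\,\mathrm{cyc}(X)$. Exponentiating, every Frobenius element $g$ close to the identity has two eigenvalues with ratio $\mathrm{cyc}(g)^b$. This contradicts purity.

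Thus the discriminant of the action on $M$ is not identically zero on $\mathfrak g_0=\mathfrak g\cap\ker d\,\mathrm{cyc}$. Neither is $d\kappa$, since $\kappa$ is anticyclotomic of infinite order. Exponentiating a small element of $\mathfrak g_0$ at which both are nonzero, we obtain $g\in G_K$ with $\mathrm{cyc}(g)=1$ and $\kappa(g)\ne1$, whose eigenvalues $\beta_1,\dots,\beta_n$ on $M$ are distinct and congruent to $1$ modulo $p$. All nontrivial powers of $g$ then have distinct eigenvalues.

There are infinitely many $\alpha$ for which $\alpha(\kappa(g))\beta_1$ is a root of unity. For each of them a power of $g$ will do. ∎

**3.6. *Proof of Lemma 3.*** We identify $\mathcal Q$ with a set of places above $p$. Choose a good $\alpha$ as in Lemma 6 such that $N=M_\alpha$ is not isomorphic to $N^c$. Comparing determinants, this excludes only finitely many $\alpha$. Let $T\subset N$ be a stable $\mathcal O$-lattice. Since $N^*\simeq N^c$ and $\mathrm{cyc}(\sigma_0)=1$, the three spaces
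$$N/(\sigma_0-1)N,\qquad N^*/(\sigma_0-1)N^*,\qquad N^*/(\sigma_0^c-1)N^*$$
are lines.

For each $\mathfrak q\in\mathcal Q$ put
$$r=r_{\mathfrak q}(M),\qquad e=\min(r,2),\qquad r'=r+2-e.$$
We must arrange that $r_{\mathfrak q}(M\otimes\hat\chi)\le r'-1$. The objects introduced below depend on $\mathfrak q$, except for $\sigma$, $\ell$ and $\chi$, which must serve for all $\mathfrak q\in\mathcal Q$.

*Step 1. Adding a prime to $S$.* Let $Y_S$ be the cokernel of the transpose of the first differential of $C_{\mathfrak q}(S,T)$. It has rank $r$. Let $D_S$ be the mapping fiber of
$$R\Gamma(G_S,T^*)\to\bigoplus_{v\in S,\ v\ne\mathfrak q}R\Gamma(K_v,T^*).$$
Global duality ([Nek06, Th. 6.3.4]) identifies $D_S$ with $R\mathrm{Hom}(C_{\mathfrak q}(S,T),\mathcal O)[-3]$, so that $Y_S=H^2(D_S)$. Furthermore
$$H^1(D_S)\otimes E=\mathrm{Sel}_{\bar{\mathfrak q}}(N^*)\simeq\mathrm{Sel}_{\mathfrak q}(N)$$
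has dimension $r$.

Let $\ell=\mathfrak l\bar{\mathfrak l}$ be a split prime outside $S$, and $S'=S\cup\{\mathfrak l,\bar{\mathfrak l}\}$. If $g\in G_S$ is an arithmetic Frobenius at $\mathfrak l$, then $g^c$ is one at $\bar{\mathfrak l}$. The cone of $D_{S'}\to D_S$ is the cohomology of the two residue fields with coefficients in $T^*$. This gives an exact sequence
$$H^1(D_S)\to T^*/(g-1)T^*\oplus T^*/(g^c-1)T^*\to Y_{S'}\to Y_S\to0,\tag{7}$$
in which the first map is evaluation of cocycles at $g$ and $g^c$.

Choose cocycles $y_1,\dots,y_e:G_S\to T^*$ coming from linearly independent classes in $H^1(D_S)$. Choose also a cocycle $x:G_S\to T$ coming from a nontorsion class in $H^1(C_{\mathfrak q}(S,T))$. For any $g\in G_S$, let $Q(g)$ be the quotient of the second term of (7) by the $e$ vectors $(y_i(g),y_i(g^c))$.

*Step 2. There is $\sigma\in G_S$ such that, for all $\mathfrak q\in\mathcal Q$,*
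$$\mathrm{cyc}(\sigma)=1,\qquad \operatorname{rank}Q(\sigma)=2-e,\qquad x(\sigma)\notin(\sigma-1)N.\tag{8}$$
Let $\mathcal H$ be the kernel of $G_S$ on $N\oplus N^*$. It is stable under $c$, and $\mathrm{cyc}$ is trivial on it. The Lie algebra of $G_S/\mathcal H$ is reductive and acts semisimply on $N$ and $N^*$. It has no nonzero invariants in either. Otherwise, by irreducibility, both $N$ and $N^c\simeq N^\vee(1)$ would have finite image. By [Laz65] and [HS53] it follows that
$$H^1(G_S/\mathcal H,N)=H^1(G_S/\mathcal H,N^*)=0.$$
Hence the restrictions of the $y_i$ to $\mathcal H$ are linearly independent, and the restriction of $x$ is nonzero.

Consider the equivariant homomorphism
$$\mathcal H\to(N^*)^e\oplus(N^{*c})^e,\qquad \tau\mapsto\big((y_i(\tau))_i,\ (y_i(\tau^c))_i\big).$$
Its image spans the target over $E$. Indeed, $N^*$ and $N^{*c}$ are absolutely irreducible and not isomorphic, so a proper subrepresentation containing the image would give a linear relation among the $y_i|_{\mathcal H}$. Likewise $x(\mathcal H)$ spans $N$.

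Take $\sigma=\tau\sigma_0$ with $\tau\in\mathcal H$. Then $y_i(\sigma)=y_i(\tau)+y_i(\sigma_0)$, and similarly for $y_i(\sigma^c)$ and $x(\sigma)$. The homomorphisms involved, for all $\mathfrak q$, factor through one quotient of $\mathcal H$ that is a finite free $\mathbb Z_p$-module. On this module, each of the last two conditions in (8) holds outside the zeros of a nonzero polynomial. So they can all be met at once.

*Step 3. The choice of $\ell$.* The module $Q(g)$ has a presentation that is continuous in $g$. By (8) there are an integer $s$ and a neighborhood $\mathcal U$ of $\sigma$ such that
$$p^s\in\mathrm{Fitt}_{2-e}(Q(g))\cdot\mathrm{Fitt}_r(Y_S)\qquad(g\in\mathcal U).$$
Since $p^sx(\sigma)\notin(\sigma-1)T$, we can shrink $\mathcal U$ and find an integer $s'$ such that
$$p^sx(g)\notin(g-1)T+p^{s'}T\qquad(g\in\mathcal U).\tag{9}$$
We choose $s$, $s'$ and $\mathcal U$ to work for all $\mathfrak q\in\mathcal Q$.

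Let $\mathfrak m$ be the maximal ideal of $\mathcal O[[Z]]$ and $J=(p^{s'},Z^2)$. Choose $m_0$ with $\mathfrak m^{m_0}\subset J$, and put $m=2m_0$. Then $m\ge s'$ and $(1+Z)^{p^m}-1\in\mathfrak m^{2m_0}$. By Chebotarev's theorem there is a split prime $\ell\equiv1\pmod{p^m}$ outside $S$ having a Frobenius $g\in\mathcal U$. From (7) we get
$$p^s\in\mathrm{Fitt}_{r'}(Y_{S'}).\tag{10}$$
Since $p\nmid k(\lambda)$, the character $\tau_\ell^{(\ell-1)/p^m}$ cuts out a cyclic extension of $K$ of degree $p^m$, totally ramified above $\ell$ and unramified elsewhere. The group ring of its Galois group is
$$R=\mathcal O[[Z]]/((1+Z)^{p^m}-1),$$
and $G_{S'}$ acts diagonally on $T\otimes R$.

Let $d:R^a\to R^b$ be the first differential of $C_{\mathfrak q}(S',T\otimes R)$. Adding an acyclic summand, we may assume that $a\ge r'$. By (10), some minor $\delta$ of $d$ of size $a-r'$ has the property that its value $\delta(0)$ at $Z=0$ divides $p^s$.

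*Step 4. Some minor of $d$ of size $a-r'+1$ is not in $J$.* Suppose otherwise. Write
$$d=\begin{pmatrix}d_1&d_2\\ d_3&d_4\end{pmatrix},\qquad\det d_1=\delta,$$
and let $d_1'$ be the adjugate of $d_1$. By (5), the class of $x$ gives a vector $v=(v_1,v_2)$ in the kernel of $d(0)$. The vector
$$\tilde v=(-d_1'd_2v_2,\ \delta v_2)\in R^a$$
specializes to $\delta(0)v$ at $Z=0$. We have $d\tilde v=(0,(\delta d_4-d_3d_1'd_2)v_2)$, and the entries of $\delta d_4-d_3d_1'd_2$ are minors of size $a-r'+1$. Hence $d\tilde v\equiv0\pmod J$. By (5) again, and after adjusting by a coboundary, there is a cocycle
$$\tilde x:G_{S'}\to T\otimes R/J=(T/p^{s'}T)[Z]/(Z^2),\qquad \tilde x\equiv p^sx\pmod Z.$$

Restrict $\tilde x$ to the decomposition group at $\mathfrak l$. It factors through the tame quotient. That group is generated by a lift of $g$ and an inertia element $\gamma$ acting as $1+Z$, with $g\gamma=\gamma^\ell g$. Since $x(\gamma)=0$, we have $\tilde x(\gamma)=Zu$ for some $u\in T/p^{s'}T$. As $\ell\equiv1\pmod{p^{s'}}$, the identity $\tilde x(g\gamma)=\tilde x(\gamma^\ell g)$ reads
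$$\tilde x(g)+Z\,gu=Zu+(1+Z)\,\tilde x(g).$$
Thus $p^sx(g)\equiv(g-1)u\pmod{p^{s'}}$, contradicting (9).

*Step 5. The choice of $\chi$.* For each $\mathfrak q\in\mathcal Q$ take a minor as in Step 4, and lift it to $\mathcal O[[Z]]$. The lift is not in $\mathfrak m^{m_0}$. The ring $\mathcal O[[Z]]$ is regular and $\mathcal Q$ has at most two elements, so the product of the lifts is not in $\mathfrak m^{2m_0}$. The product of the minors is therefore nonzero in $R$, and hence nonzero at some character of the cyclic group. This character is $\hat\chi$ for a power $\chi$ of $\tau_\ell$.

By (5),
$$\dim H^1(C_{\mathfrak q}(S',N\otimes\hat\chi))\le r'-1\qquad(\mathfrak q\in\mathcal Q).$$
By (6), $r_{\mathfrak q}(M\otimes\hat\chi)\le r'-1=\max(r-1,1)$, as required. ∎
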